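\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{corl}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{ques*}{Question}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ex}{\operatorname{ex}}

\title{The Bollob\'as--Eldridge--Catlin conjecture for large graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two $n$-vertex graphs pack if they can be placed on one set of $n$ vertices with no common edge. Bollob\'as and Eldridge, and independently Catlin, conjectured that graphs of maximum degrees $\Delta_1$ and $\Delta_2$ pack whenever $(\Delta_1+1)(\Delta_2+1)\le n+1$. We prove this when $\Delta_1$ and $\Delta_2$ exceed an absolute constant. Together with a recent theorem of Lin and Yang, which covers the case where one degree is bounded, this settles the conjecture for all sufficiently large $n$.
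\end{abstract}

\maketitle

\section{Introduction}

Every graph in this paper is finite and simple. Many questions about spanning subgraphs, including those about perfect matchings, Hamilton cycles and equitable colorings, ask whether two given graphs fit on the same vertex set without sharing an edge. We write $N(v)$ for the neighborhood of a vertex $v$, $N[v]$ for $N(v)\cup\{v\}$, and $\Delta(G)$ for the maximum degree of $G$.

\begin{defn}
Two graphs $H$ and $F$ of the same order \emph{pack} if some bijection $V(H)\to V(F)$ maps no edge of $H$ to an edge of $F$.
\end{defn}

The central problem on packing dates from the 1970s.

\begin{conj}[\cite{BE,Cat}]\label{conj}
Two $n$-vertex graphs $H$ and $F$ pack if $(\Delta(H)+1)(\Delta(F)+1)\le n+1$.
\end{conj}

The bound would be best possible, and the case where $H$ is a disjoint union of equal cliques is the Hajnal--Szemer\'edi theorem \cite{HS}. The conjecture was proved for $\Delta(H)\le2$ in \cite{AB} and, for large $n$, for $\Delta(H)=3$ in \cite{CSS}. Other results assume that one graph is bipartite \cite{Csa,ABSS}, has small degeneracy \cite{BKN}, or has small codegrees \cite{CK}. For arbitrary graphs, Sauer and Spencer showed that $2\Delta(H)\Delta(F)<n$ suffices \cite{SS}. The best general bound so far is due to Kaul, Kostochka and Yu.

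\begin{theo}[\cite{KKY}]\label{theo:KKY}
Two $n$-vertex graphs $H$ and $F$ with $\Delta(H),\Delta(F)\ge300$ pack if $(\Delta(H)+1)(\Delta(F)+1)\le0.6n+1$.
\end{theo}

Very recently, Lin and Yang obtained the exact bound when one degree is fixed.

\begin{theo}[\cite{LY}]\label{theo:LY}
For every $k$ there is $n_0(k)$ such that Conjecture~\ref{conj} holds whenever $\Delta(H)\le k$ and $n\ge n_0(k)$.
\end{theo}

Our result replaces the constant $0.6$ in Theorem~\ref{theo:KKY} by $1$ for large degrees, with no error term and no assumption on the structure of the graphs.

\begin{theo}\label{theo:main}
There is a constant $\Delta_0$ such that two $n$-vertex graphs $H$ and $F$ with $\Delta(H),\Delta(F)\ge\Delta_0$ pack if $(\Delta(H)+1)(\Delta(F)+1)\le n+1$.
\end{theo}

The proof does not use Theorem~\ref{theo:LY}. Applying that theorem with $k=\Delta_0$ gives the following.

\begin{corl}
Conjecture~\ref{conj} holds for all sufficiently large $n$.
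\end{corl}

According to \cite{LY}, Kun announced a proof for large $n$ in 2009, but no manuscript followed.

In outline, our proof resembles the two-stage procedure that Dhawan \cite{Dha}, following Chakraborti \cite{Cha}, used for balanced colorings, where the class sizes are also subject to exact constraints. There, a random first stage leaves many options alive, because the events that destroy an option overlap. The classes are then trimmed, and a matching argument deals with the small remainder. In our setting, the vertices of one graph act as colors for the other. In \cite{Dha} the gain from overlaps comes from Harris's inequality. Our random choices also conflict with each other, so we count the overlaps directly (Lemmas~\ref{lem:nibble} and~\ref{lem:seeds}). The gain vanishes where both graphs look like unions of cliques, and much of the work goes into joining those parts to the rest without any loss.

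Several ideas are borrowed. The decomposition into near-cliques and sparse vertices, and the use of repeated colors in sparse neighborhoods, come from Reed and Molloy \cite{Reed,MR}. The final exchanges are of the kind used in \cite{SS,KKY}, and trading one vertex for two of its private neighbors is a step from \cite{KK}. Lemma~\ref{lem:over} is close to the treatment of load constraints in \cite{HSr2}, and the path count in Lemma~\ref{lem:walk} is in the style of \cite{Ros}.

Our constant $\Delta_0$ is enormous, which leaves a natural problem.

\begin{ques*}
Can Theorem~\ref{theo:main} be proved with a moderate value of $\Delta_0$, such as the one in Theorem~\ref{theo:KKY}?
\end{ques*}

In \S\ref{sec:prelim} we collect our tools. We prove Theorem~\ref{theo:main} in \S\ref{sec:dense} when both graphs are close to unions of cliques, and in \S\ref{sec:sparse} otherwise.

\section{Preliminaries}\label{sec:prelim}

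Let $X=V(H)$ and $Y=V(F)$. Let $a\ge\Delta(H)$ and $b\ge\Delta(F)$, and put $A=a+1$, $B=b+1$ and $r=n-AB\ge-1$. By increasing $a$ and $b$ and then adding edges, we may assume that $r<\min\{A,B\}$, that all but at most $A$ vertices of $H$ have degree $a$, and that all but at most $B$ vertices of $F$ have degree $b$. A term $o(1)$ tends to zero as $\min\{a,b\}\to\infty$ with all constants fixed. Thus $ab=(1-o(1))n$. We write $s\ll t$ if $s>0$ is small enough in terms of $t$ and the constants chosen before it. We do not assume $a\le b$, and we freely use the mirror image of any statement, with $H$ and $F$ exchanged.

A vertex $y\in Y$ is \emph{$\zeta$-sparse} if $N(y)$ spans at most $(1-\zeta)\binom b2$ edges. Two pairs $(x,y),(x',y')\in X\times Y$ \emph{conflict} if $xx'\in E(H)$ and $yy'\in E(F)$. Distinct pairs \emph{clash} if they conflict or share a vertex. A \emph{partial packing} is a set of pairs with no clash; we seek one of size $n$. Let $N(e)$ be the set of pairs that conflict with $e$. For a set $P$ of pairs put $M_P(e)=|N(e)\cap P|$. We call $e$ \emph{blocked} if $M_P(e)>0$, and let $h_P$ be the indicator of the unblocked pairs.

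A set $T\subseteq Y$ is \emph{even} if every vertex has at most $(|T|/|Y|+o(1))b$ neighbors in it. The \emph{excess} of $x$ in $T$ is $\ex_P(x,T)=\sum_{y\in T}(M_P(x,y)-1)_+$. It cannot decrease when $P$ grows. Summing the identity $h_P=1-M_P+(M_P-1)_+$ gives the following.

\begin{fact}\label{fact:excess}
If $T$ is even and a partial packing $P$ covers $d$ neighbors of $x$, then $(x,y)$ is unblocked for at least $(1-d/a)|T|+\ex_P(x,T)-o(n)$ vertices $y\in T$.
\end{fact}

\subsection{Standard tools}
We use the inequalities of Chernoff and Azuma, Szemer\'edi's regularity lemma \cite{AS}, Birkhoff's theorem, and the integrality of network flows. We also need the next three results.

\begin{theo}[\cite{HS}]\label{theo:HS}
If $p>\Delta(G)$, then $G$ has a proper $p$-coloring whose class sizes differ by at most one.
\end{theo}

\begin{theo}[Linking property; \cite{FF}]\label{theo:link}
Prescribe an integer interval for each row sum and each column sum of a $0$--$1$ matrix. Suppose one matrix meets all upper bounds and the lower bounds for rows, and another meets all upper bounds and the lower bounds for columns. Then some matrix meets all the bounds.
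\end{theo}

\begin{theo}[Local lemma; \cite{AS}]\label{theo:LLL}
Give each event $E$ in a finite family a subfamily $\Gamma(E)$ and a number $x_E\in[0,1)$. Suppose that, conditioned on the failure of any set of other events outside $\Gamma(E)$, the probability of $E$ is at most $x_E\prod_{E'\in\Gamma(E)}(1-x_{E'})$. Then with positive probability no event occurs.
\end{theo}

The hypothesis holds in both of the following situations.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Each event $E$ depends on $|E|$ variables from an independent family, and the events depending on any one variable satisfy $\sum2^{|E|}\P[E]\le1/2$.
\item\label{L2} Each event prescribes at most four values of some independent uniformly random bijections, and the events involving any one element of a domain or range have total probability at most $1/100$ (see \cite{LS,HSr1}).
\end{enumerate}

To \emph{split} $Y$ into \emph{zones}, we assign its vertices independently to a bounded number of sets, with prescribed probabilities. Consider statistics that each depend on at most $b^{10}$ vertices, with each vertex affecting at most $b^{10}$ of them. By Azuma's inequality and the local lemma, we may fix an outcome in which each statistic is within $b^{1/10}(\sum_vc_v^2)^{1/2}$ of its mean, where $c_v$ bounds the effect of $v$. We always do this for the numbers of vertices, and of nonadjacent pairs, that each zone has in each neighborhood, and in the parts of neighborhoods and near-cliques that occur in the argument. Cutting a large set into pieces of size $b$ also controls its intersection with each zone. In particular, a zone whose probability is the same for all vertices is even.

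\subsection{Random partial packings}
For functions $u,v$ on $X\times Y$, write $u\succeq v$ if $\sum_{X'\times Y'}(u-v)\ge-o(|X||Y|)$ uniformly over $X'\subseteq X$ and $Y'\subseteq Y$. Write $u\approx v$ if also $v\succeq u$. The next lemma is also applied to auxiliary graphs, so we state it in general.

\begin{Lemma}\label{lem:nibble}
Fix $\alpha,\delta\in(0,1/2)$. Let $H,F$ be graphs on sets $X,Y$ of size $N$, with maximum degrees at most $a,b$, where $N/2\le ab\le N$. Let $X_0,\dots,X_s\subseteq X$ and $Y_0,\dots,Y_s\subseteq Y$ be disjoint, where $s\le2$, $|X_c|=|Y_c|\ge\alpha N$, and each $X_c$ is even. Let $\chi(e)$ be $10^{-5}|X_0|^{-2}$ times the number of two-element partial packings in $N(e)\cap(X_0\times Y_0)$. There is a random partial packing $P=P_0\cup P_1\subseteq\bigcup_cX_c\times Y_c$, with $P_0\subseteq X_0\times Y_0$, such that the following hold for some $\Lambda=O(\alpha^{-1}\log(1/\delta))$.
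\begin{enumerate}[label=\textup{(N\arabic*)}]
\item\label{N1} If $|Q|\le\log^2N$, then $\P[Q\subseteq P_0]$ and $\P[Q\subseteq P_1\mid P_0]$ are at most $(\Lambda/N)^{|Q|}$.
\item\label{N2} With probability $1-o(1)$, $P_0$ satisfies $\mathbf 1[M_{P_0}\ge2]\succeq\chi$ and has the following property. With conditional probability at least $0.9$, $P$ covers all but $\delta N$ vertices of $\bigcup X_c$, and $h_P(x,y)\succeq1-\deg(y)/b+\chi(x,y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Construction of $P_0$.} Make each pair of $X_0\times Y_0$ a candidate independently with probability $q=1/(100|X_0|)$. Each $N(e)$ contains at most $2|X_0|$ such pairs. Put a candidate in $P_0$ if it clashes with no other candidate and an independent coin shows heads. Choose the coins so that each pair is kept with probability exactly $0.9q$. Each vertex of $X_0\cup Y_0$ is then covered with probability $g=0.009$. Each packing counted by $\chi(e)$ equals $N(e)\cap P_0$ with probability at least $q^2/2$. So for $e=(x,y)$,
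\[
\P[M_{P_0}(e)\ge2]\ge\chi(e),\qquad \E h_{P_0}(e)\ge1-g|N(y)\cap Y_0|/b+\chi(e)-o(1).
\]

Let $\phi$ be $h_{P_0}$ or $\mathbf 1[M_{P_0}\ge2]$, and let $D=\phi-\E\phi$. We claim that $D\approx0$ with high probability. By Cauchy--Schwarz, it suffices to show that $\E\prod_{i=1}^4D(e_i)=o(1)$ for the corners $e_1,\dots,e_4$ of a uniformly random $2\times2$ rectangle. Resample the choices on $N(e_1)$ and on all pairs that clash with a candidate in $N(e_1)$. The new sample is independent of $\phi(e_1)$. It gives the same values of $\phi(e_2),\phi(e_3),\phi(e_4)$ unless a chain of at most three successively clashing candidates, from either sample, leads from $N(e_1)$ to another $N(e_i)$. The expected number of chains starting in $N(e_1)$ is $O(1)$. Each ends in another $N(e_i)$ with probability $O((a+b)/N)=o(1)$, which proves the claim.

The same resampling shows that the events that two given vertices on the same side are covered have covariance $o(1)$. Indeed, a pair avoiding a vertex clashes with at most $a+b$ pairs containing it. By Chebyshev's inequality, with high probability $P_0$ covers a fraction $g+o(1)$ of $X_0$, and a fraction $g$ of each set $N(x)\cap X_0$ and $N(y)\cap Y_0$, up to average errors $o(a)$ and $o(b)$. Fix such a $P_0$, and let $d(y)$ count the uncovered neighbors of $y$ in $\bigcup Y_c$.

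\emph{Construction of $P_1$.} Let $T$ be a large constant and let $L\to\infty$ slowly. Order the uncovered vertices of each $X_c$ and $Y_c$ at random. Cut each order into $T$ equal slots, and each slot into blocks of size $L$, ignoring remainders. Pair the corresponding slots and blocks of $X_c$ and $Y_c$. For $1\le t\le(1-\delta/8)T$, round $t$ chooses a matching $Q_t$ between the $t$-th slots that, with high probability, covers all but $o(N)$ of their vertices and satisfies
\begin{equation}\label{eq:round}
d(y)/(Tb)\succeq M_{Q_t}(x,y).
\end{equation}
If any of these likely events fails, we stop.

Let $h$ indicate the pairs unblocked by $P_0\cup Q_1\cup\dots\cup Q_{t-1}$. By the estimates so far, $h\succeq(1-t/T)/2$. Take a regular partition for $h$, with error tending to zero slowly, and divide $h$ on each pair of parts by its density there. This gives a function $W\approx1$ with $0\le W\le K_th$, where $K_t=4/(1-t/T)$.

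Reveal the $t$-th slots, and then their blocks. By Chebyshev's inequality, all but an expected fraction $o(1)$ of the lines of $W$ in paired blocks have sum $(1+o(1))L$. Replace the other lines by zeros and divide by $(1+o(1))L\ge L$ to get doubly substochastic matrices. By Birkhoff's theorem, we may choose independent matchings in the blocks with these marginals. Their union $Q_t$ has the required size with high probability.

For given $X',Y'$, the sum of $M_{Q_t}$ over $X'\times Y'$ is $ab\sum_{(x,y)\in Q_t}f(x)f'(y)$, where $f(x)=|N(x)\cap X'|/a$ and $f'(y)=|N(y)\cap Y'|/b$. As $W\approx1$, the expected contribution of paired slots $U,V$ to the last sum is at most $(\sum_Uf)(\sum_Vf')/|U|+o(N)$. Since $X_c$ is even and the slots are random, with high probability $\sum_Uf\le|U||X'|/N+o(N)$ for all $X'$. Likewise the sums $\sum_Vf'$ add up to $\sum_{Y'}d(y)/(Tb)+o(N)$. This is \eqref{eq:round} in expectation.

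For fixed $f,f'$ with values in $[0,1]$, a deviation of $\xi N$ has probability $\exp(-\Omega(\xi^2N/L^2))$, by Azuma's inequality. Sampling $X'$ at rate $a^{-1/2}$ shows that every $f$ is within $\ell_1$-distance $o(N)$ of one of $\exp(O(Na^{-1/3}))$ functions, and similarly for $f'$. A union bound proves \eqref{eq:round}.

Let $P_1$ be the union of the $Q_t$, after deleting all pairs that conflict within a round. Given the orders, a set $Q$ is chosen only if each of its pairs lies in paired blocks. In that case the probability is at most $\prod K_t/L$, over the paired blocks that meet $Q$. Now reveal the locations of the pairs of $Q$ one at a time. A pair falls in new paired blocks of round $t$ with probability $O(L/(T\alpha N))$, and in old ones with probability $O(|Q|L^2/(\alpha N)^2)$. As $\sum_tK_t/T=O(\log(1/\delta))$, this proves \ref{N1}. The same computation bounds the expected number of deleted pairs by $O(N/(\alpha^2\delta^2T))$. Summing \eqref{eq:round} completes \ref{N2}.
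\end{proof}

By \ref{N2}, $P_0$ gives excess to most of the vertices that can receive it. The next lemma deals with the exceptions.

\begin{Lemma}\label{lem:seeds}
Fix a small $\kappa>0$. Let $U\subseteq X$ with $|U|\le\kappa^7n$, let $T\subseteq Y$, and call some pairs in $U\times Y$ \emph{allowed}. Call $x\in X$ \emph{served} if there are at least $\kappa na^2b^2$ choices of a vertex $y\in T$ and a partial packing of two allowed pairs in $N((x,y))$. Then there is a partial packing $Q$ of allowed pairs with $\ex_Q(x,T)\ge\kappa^4n$ for every served $x$. Moreover, $Q$ can be chosen to contain no member of a given family $\mathcal O$, provided $\sum_{O\in\mathcal O:\,e\in O}2^{|O|}n^{1-|O|}\le\kappa^7$ for every pair $e$.
\end{Lemma}

\begin{proof}
Split off $U_0\subseteq U$ with probability $g=\kappa/1000$. Every vertex has at most $2ga$ neighbors in $U_0$, and we may assume each served vertex retains $\kappa g^2na^2b^2/2$ choices. Order $U_0$, and give each $u\in U_0$ an independent uniform $\xi_u\in Y$. Say $u$ is \emph{lost} if $(u,\xi_u)$ conflicts with $(v,\xi_v)$ for some $v<u$. Let $Q$ consist of the allowed pairs $(u,\xi_u)$ with $u$ not lost.

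Fix a served $x$, put $V=N(x)\cap U_0$, and condition on all variables outside $V$. For $u\in V$, let $\Phi_u$ count the pairs $(y,s)$ with $y\in T$ and $s\in N(y)$ such that
\begin{itemize}
\item $(u,s)$ is allowed and conflicts with no $(v,\xi_v)$ with $v<u$, and
\item $y\in N(\xi_{u'})$ for some $u'<u$ in $V$ with $(u',\xi_{u'})$ allowed.
\end{itemize}
Consider a retained choice $y,(u',s'),(u,s)$ with $u'<u$. The variables outside $V$ block $(u,s)$ for at most $8g^3na^2b^2$ choices. Any other choice contributes to $\Phi_u$ if $\xi_{u'}=s'$ and no other earlier variable of $V$ lies in $N(y)\cup N(s)$. This has probability at least $(1-4g)/n$, and these events are disjoint for fixed $u,y,s$. Hence $\E\sum\Phi_u\ge0.4\kappa g^2a^2b^2$. One variable changes this sum by $O(gab^2)$. Also, each $u$ is lost with conditional probability at most $2g$. So, outside an event of probability $\exp(-\Omega(\kappa^5a))$, the sum is at least $0.3\kappa g^2a^2b^2$ and at most $8g^2a$ vertices of $V$ are lost.

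Expose the variables of $V$ in order. The step at $u$ raises the excess of $x$ by at most $b$. Its conditional mean is at least $(\Phi_u-b^2l)/n$, where $l$ vertices of $V$ have been lost so far. By Azuma's inequality, the event $E_x=\{\ex_Q(x,T)<\kappa^4n\}$ has probability at most $e^{-2ca}$, where $c=\Omega(\kappa^5)$. This holds whatever the variables outside $V$ are.

Apply Theorem~\ref{theo:LLL} to the events $E_x$, with numbers $e^{-ca}$, together with the events that $\xi_u=\xi_v$ or that a member of $\mathcal O$ is drawn, with numbers $2^{|E|}\P[E]$. The numbers of the events depending on one variable sum to $O(\kappa^7)$. For $\Gamma(E_x)$ we need only the events depending on a variable of $V$, and their factors multiply to $\exp(-O(\kappa^7a))\ge e^{-ca}$. So all these events can be avoided.
\end{proof}

\subsection{Rows, columns and cells}\label{sec:cells}
Fix constants $\eps\ll w\ll\theta\ll\pi\le1/100$. From now on, implied constants may depend on $w,\theta,\pi$ and on constants chosen before them. They depend on $\eps$ only when this is indicated.

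\begin{Lemma}\label{lem:dec}
There is a partition $Y=Z\cup D_1\cup\dots\cup D_m$, and there are disjoint independent sets $\bar z$ for $z\in Z$, with the following properties. The set $\bar z$ consists of $z$ and at most one \emph{partner} from each $D_j$. Writing $d'_j=B-|D_j|$, and $D_j^-$ for the set of non-partners in $D_j$:
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} $0\le d'_j=O(\eps^2b)$, there are $O(d'_j)$ partners in $D_j$, and $O(d'_jb)$ edges leave $D_j$.
\item\label{D2} Every vertex of $D_j$ has at least $(1-2\eps)b$ neighbors in $D_j^-$.
\item\label{D3} A vertex of $Z$ has at least $wb/2$ neighbors in $D_j^-$ if it has a partner in $D_j$, and fewer than $wb$ otherwise.
\item\label{D4} A vertex of $Z$ with no partner is $\eps^3$-sparse. A vertex that lies in $D_j$ or has a partner there is $(\Omega(\eps d'_j/b)-o(1))$-sparse.
\end{enumerate}
\end{Lemma}

\begin{proof}
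Let $\zeta(y)$ be the largest $\zeta$ for which $y$ is $\zeta$-sparse. Choose $y_1,y_2,\dots$ for as long as possible, where $y_j$ minimizes $\zeta$ among the vertices $y$ with $\zeta(y)<\eps^3$ and $|N[y]\cap N[y_i]|<b/2$ for all $i<j$. Put $W_j=N[y_j]$ and $u_j=\zeta(y_j)b/\eps\le\eps^2b$. Let $K_j$ be the set of vertices with at least $(1-\eps)b$ neighbors in $W_j$. These sets are disjoint. We have $\sum_{y\in W_j}(b-|N(y)\cap W_j|)\le2\eps u_jb$. Hence $|K_j\triangle W_j|=O(u_j)$, $|K_j|=B+O(u_j)$, and $O(u_jb)$ edges leave $K_j$.

Call $v\notin K_j$ \emph{attached} to $K_j$ if it has at least $wb$ neighbors there. There are $O(u_j)$ such vertices, and they lie in no $K_i$. Each has at least $\eps b/2$ non-neighbors in $K_j$, and at least $wb/2$ if it is also attached to another set. So we can greedily give it a partner in every set to which it is attached, keeping the sets $\bar v$ disjoint and independent. Let $\Pi$ be the set of these partners in $K_j$.

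Choose a matching $M$ of non-edges in $K_j\setminus\Pi$, maximal subject to $|M|\le\lceil Cu_j\rceil$ for a large constant $C$. Remove one end of each, with the other end as its partner, and call the remaining set $D_j$. If $|M|=\lceil Cu_j\rceil$, then $|M|/2\le d'_j\le2|M|$, and \ref{D1} follows. Otherwise $Q=K_j\setminus(\Pi\cup V(M))$ is a clique. Let $d$ be the average number of neighbors its vertices have outside $K_j$, so $d\ge w|\Pi|/2$. Averaging degrees over $Q$ gives
\[
|Q|-1+(1-O(\eps))(|\Pi|+2|M|)+d\le b.
\]
Thus $d'_j=B-|Q|-|\Pi|-|M|\ge(d+|M|)/2$, and \ref{D1} follows again. Properties \ref{D2} and \ref{D3} are immediate.

A vertex $v$ with $\zeta(v)<\eps^3$ satisfies $|N[v]\cap W_i|\ge b/2$ for some $i$ with $\zeta(y_i)\le\zeta(v)$. It has at least $b/3$ neighbors in $K_i$, so it lies in $K_i$ or is attached to it. It cannot have $wb$ neighbors in another $K_j$, since then $\zeta(v)=\Omega(w)$. As $d'_j=O(u_j+1)$, this proves \ref{D4}.
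\end{proof}

We call $D_j$ a \emph{column}, $D_j^-$ its \emph{core}, and $\bar z$ a \emph{$Y$-bundle}. A vertex of $Z$ with a partner is a \emph{head}, and $Z^\circ$ is the set of the other vertices of $Z$. Applied to $H$, the lemma gives \emph{rows} $C_1,\dots,C_p$, numbers $d_i=A-|C_i|$, a set $Z_X$, and $X$-bundles.

For $z\in Z$, let $\rho(z)b$ be the number of its neighbors in cores. Let $\omega_j(z)b$ be the number of edges from $\bar z$ to $D_j^-$, except that $\omega_j(z)=0$ if $z$ has a partner in $D_j$. Since $z$ has at most $2\rho(z)/w$ partners, $\omega_j(z)\le2w$ and $\sum_j\omega_j(z)\le2\rho(z)$. Define a graph $G$ on $Z$ by joining two vertices if an edge of $F$ joins their bundles, or if they have partners in the same column.

\begin{fact}\label{fact:G}
We have $\deg_G(z)\le(1-\rho(z)/2)b$. If all vertices of $Z^\circ$ are $\zeta_0$-sparse in $F$, then every neighborhood in $G$ spans at most $(1-\zeta)b^2/2$ edges, for any $\zeta\le w\zeta_0/40$. In particular we may take $\zeta=\eps^4$.
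\end{fact}

\begin{proof}
Each partner contributes at most $3\eps b$ to the degree. This gives the first claim, and shows that heads have degree at most $(1-w/4)b$. Suppose $z\in Z^\circ$ has $b-h$ neighbors in $Z^\circ$. If $h\le\zeta_0b/10$, its neighborhood in $G$ spans at most $(1-\zeta_0)b^2/2+hb$ edges. Otherwise the degrees of its neighbors sum to at most $b^2-hwb/4$.
\end{proof}

A set $C_i\times D_j$ is a \emph{cell}. We choose the pairs inside cells last, and until then we keep every cell usable. Split off a \emph{witness zone}, with probability $\pi$, in the cores of each graph. An \emph{item} is one of the following:
\begin{itemize}
\item a \emph{placed bundle}, which matches a $Y$-bundle to distinct core vertices of one row, or an $X$-bundle to distinct core vertices of one column;
\item a single pair in $X\times Z^\circ$;
\item a \emph{witness}, which is a pair in a cell with both vertices in the witness zones.
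\end{itemize}
Only witnesses may use the witness zones. Two items are \emph{compatible} if their pairs do not clash, or if one is a witness in a cell that contains a pair of the other. The \emph{load} of an item on $C_i\times D_j$ is zero if the item has a pair in this cell. Otherwise it is $\sum_e|N(e)\cap(C_i^-\times D_j^-)|/(ab)$, over the pairs $e$ of the item. Each load is at most $2w$, and the loads of one item sum to at most $3/w$.

\begin{Lemma}\label{lem:over}
Suppose that objects $o$ have loads as above, and weights $p(o)\le\eps$ such that the weighted load on each cell is at most $\sqrt\eps$. There is a family of sets of objects, called \emph{overloads}, with these properties. A set containing no overload puts load at most $\theta$ on each cell. For every $o$, the overloads $O\ni o$ satisfy $\sum_O2^{|O|}\prod_{o'\in O\setminus\{o\}}p(o')\le\eps^{500}$. If all nonzero loads are at least $2^{-s}$, then overloads have size at most $s+1$.
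\end{Lemma}

\begin{proof}
For each cell and each $s$, divide the objects with load in $(2^{-s-1},2^{-s}]$ into groups of weight at most $2s\eps^{1/4}$, all but one of weight at least $s\eps^{1/4}$. The overloads are the $(s+1)$-subsets of these groups. Only $s\ge\log_2(1/4w)$ occurs. Without an overload, the load is at most $\sum_ss2^{-s}+2\eps^{1/4}\le\theta$. An object lies in at most $2^{s+3}/w$ groups for each $s$. So the sum in the statement is at most $\sum_s2^{2s+4}w^{-1}(6\eps^{1/4})^s\le\eps^{500}$.
\end{proof}

A \emph{configuration} is a set of pairwise compatible items, in which each non-witness is labeled \emph{base} or \emph{added}, such that:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} the base items put load at most $10\theta$ on each cell;
\item\label{C2} the added items cover at most $\sqrt\eps\,a$ vertices of each row and $\sqrt\eps\,b$ of each column;
\item\label{C3} a cell has one witness if the added items and witnesses put load more than $\theta$ on it, and none otherwise.
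\end{enumerate}
We create base items at most five times, each time with load at most $2\theta$, so \ref{C1} always holds.

\begin{Lemma}\label{lem:update}
In a configuration, the number of witnesses in row $i$ is
\begin{equation}\label{eq:wit}
O\Big(d_i+\sum\rho(z)\Big)=O(\sqrt\eps\,a),
\end{equation}
where the sum is over the $z\in Z$ matched into row $i$ by added items. The total number of witnesses is at most a constant times the number of added items.

Suppose we delete some non-witness items and adjoin new ones, of total load at most $2\theta$ on each cell, preserving compatibility, \ref{C1} and \ref{C2}. Then \ref{C3} can be restored by deleting and creating witnesses.
\end{Lemma}

\begin{proof}
Sum the loads of the non-base items over the cells of row $i$. Pairs with a vertex in $X\setminus C_i$ contribute $O(d_i)$ by \ref{D1}, and so do the partners in $C_i$. An item matching $z$ into the row contributes at most $2\rho(z)$. A witness in the row contributes at most $2\eps$, while its own cell receives more than $\theta$. This gives \eqref{eq:wit}, and summing over all cells gives the total. The same computation bounds the number of cells with non-base load above $\theta$, even if some of them have no witness yet.

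To restore \ref{C3}, first delete superfluous witnesses for as long as there are any. Call a cell \emph{waiting} if it needs a witness. Its total load is at most $13\theta$, so it has at least $\pi^2ab/2$ possible witnesses compatible with the present items. Let each waiting cell choose one uniformly.

A pair in a cell conflicts with $O(\eps ab)$ pairs outside that cell. So the expected new load on any cell is $O(\eps)$. With \eqref{eq:wit}, it also follows that the clashes involving one waiting cell have total probability $O(\sqrt\eps)$. By \ref{L1}, we can avoid all clashes and overloads. Any newly waiting cell has non-base load at most $2\theta$, so we may repeat until none is waiting.
\end{proof}

We apply Lemma~\ref{lem:update} without comment after each change to a configuration. Let $t_i$ be the number of vertices of $C_i$ matched to $Z$, and $t'_j$ the number of vertices of $D_j$ matched to $Z_X$.

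\begin{Lemma}\label{lem:complete}
Consider a configuration with $|C_i|-t_i\ge\pi a$ and $|D_j|-t'_j\ge\pi b$ for all $i,j$, in which the pairs inside cells cover $O(\sqrt\eps\,a)$ vertices of each row and $O(\sqrt\eps\,b)$ of each column. Let $\mathcal N$ be a set of cells with at most $|C_i|-t_i$ in row $i$ and at most $|D_j|-t'_j$ in column $j$. Then the pairs of the configuration that meet $Z\cup Z_X$ extend to a partial packing by one pair from each cell of $\mathcal N$.
\end{Lemma}

\begin{proof}
In each cell of $\mathcal N$, keep one pair of a bundle if there is one, and otherwise keep the witness if there is one. Discard all other pairs inside cells. What remains is a partial packing, and it leaves a fraction at least $\pi/2$ of each row and column uncovered. In each row and each column, assign the uncovered vertices by a uniformly random bijection to the empty cells of $\mathcal N$ and some dummies. This puts a pair in each empty cell. The bad events are that a given blocked pair is chosen, and that two given conflicting pairs are chosen. They have probabilities $O(1/(\pi^2ab))$, with an absolute constant, and $O(1/(ab)^2)$.

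An empty cell contains at most $12\theta ab$ blocked pairs. An uncovered $x\in C_i$ lies in at most $25\theta ab$ blocked pairs of empty cells. Indeed, its neighbors outside $C_i$ block at most $2\eps ab$ pairs. Each neighbor inside $C_i$ is adjacent to most of $C_i^-$, so these neighbors together block at most $23\theta b$ pairs at $x$ in each empty cell.

The events of the second kind at a given cell or vertex have total probability $O(\eps)$, since a pair conflicts with $O(\eps ab)$ pairs in other cells. As $\theta\ll\pi$, we may apply \ref{L2}.
\end{proof}

Let $\sigma'\ll\sigma\ll\eps$. We call $Y$ \emph{dense} if $|Z|+\sum_jd'_j\le\sigma n$. By \ref{D1} and \ref{D4}, this holds whenever $F$ has fewer than $\sigma'n$ vertices that are $\sigma'$-sparse. We write $o_\sigma(1)$ for a term that can be made arbitrarily small, with $\eps$ fixed, by taking $\sigma$ small and then $a,b$ large.

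\section{Proof of Theorem~\ref{theo:main}: the dense case}\label{sec:dense}

Throughout this section $Y$ is dense. We prove the following two statements; the first is needed in \S\ref{sec:sparse}.

\begin{Lemma}\label{lem:dense}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{dense1} After dissolving $O_\eps(1)$ columns as described below, there is a configuration of $Y$-bundles and $O(\sigma n)$ witnesses with $t_i\ge|C_i|-m$ for all $i$. The bundles are placed in the anchor zone defined below.
\item\label{dense2} If $X$ is dense as well, then $H$ and $F$ pack.
\end{enumerate}
\end{Lemma}

We use the parameters
\[
n^*=\max\{n,AB\},\quad k=\frac{|Z|}B,\quad q=A-m,\quad\lambda_i=\frac{|C_i||Z|}{n^*},\quad s_j=1-\frac{A|D_j|}{n^*},\quad S=\sum_js_j.
\]
Direct calculation gives
\begin{equation}\label{eq:par}
|Z|=qB+r+\sum_jd'_j,\qquad S=k-q+o_\sigma(1),\qquad\lambda_i\le\min\{k,q+S\},\qquad0\le s_j-d'_j/B=o(1).
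\end{equation}
Call a vector $\tau$ of nonnegative integers \emph{sufficient} if some $0$--$1$ matrix has row sums $|C_i|-\tau_i$ and column sums at most $|D_j|$. This forces $\tau_i\ge|C_i|-m=q-d_i$.

\begin{Lemma}\label{lem:suff}
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{Sa} For any set $R$ of rows, there is a sufficient $\tau$ with $\tau_i\in\{\lfloor\lambda_i\rfloor,\lceil\lambda_i\rceil\}$, $\sum_R\tau_i\le\lceil\sum_R\lambda_i\rceil$ and $\sum\tau_i\le|Z|$.
\item\label{Sb} If $S>0$, $\sum\tau_i\ge\sum\lambda_i$ and $-S\le\tau_i-\lambda_i\le S/(2\max s_j)$ for all $i$, then $\tau$ is sufficient.
\item\label{Sc} Suppose $\tau_i>0$ and a matrix for $\tau$ has a zero at $(i,j)$. Lower $\tau_i$ by one. Either the result is sufficient, or there are $|D_j|$ rows $i'$ such that raising $\tau_{i'}$ by one makes it so.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let row $i$ send $|C_i||D_j|/n^*\le1$ to each column $j$, and $\lambda_i$ to $Z$. Column $j$ receives at most $|D_j|$, and the total sent falls short of $\sum|C_i|$ by less than one. The constraints in \ref{Sa} are integer capacities in a network, so an integral flow sends all of $\sum|C_i|$.

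For \ref{Sb}, send $\tau_i$ to $Z$ and add $(\lambda_i-\tau_i)s_j/S$ to the amount sent from row $i$ to column $j$. The old amount lies in $[1/2,1-s_j]$, so the new one lies in $[0,1]$. The same argument applies.

For \ref{Sc}, change the zero to a one. If column $j$ overflows, delete any other one in it.
\end{proof}

Let $K_0$ be large in terms of $\eps$. We say that $Y$ has \emph{type 1} if $S\ge\eps^{-6}(k+1)$. Otherwise it has \emph{type 2} if $k<K_0$, and \emph{type 3} if $k\ge K_0$.

In type 2 we modify the decomposition. Order the columns so that $d'_1\ge d'_2\ge\cdots$, and take the least $h$ with $(K_0+h)d'_h\le\eps b$. Since $\sum d'_j=O_\eps(b)$ and the harmonic series diverges, $h=O_\eps(1)$. \emph{Dissolve} the first $h-1$ columns: move their vertices to $Z$, and let them cease to be partners. Recompute all the parameters. Properties \ref{D1}--\ref{D3} persist, $k=O_\eps(1)$, and
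\begin{equation}\label{eq:diss}
(k+1)d'_j\le\eps b\quad\text{for all }j.
\end{equation}
By \ref{D4}, Fact~\ref{fact:G} still holds with some $\zeta=\Omega_\eps(1)$. In types 1 and 3 we keep $\zeta=\eps^4$.

Put $\eta=\zeta/1000$ and $K=\eps^{-6}/\eta+2$. Row $i$ is \emph{usable} if $d_i\le\sqrt\sigma\,a$, and \emph{tight} if $d_i\le K(k+1)$. Tight rows are usable, and any other row has $|C_i|<m$. Let $p_0\le(1+o_\sigma(1))B$ be the number of tight rows.

By \ref{D1}, $90\%$ of the vertices of a usable row $i$ are core vertices with $O(d_i+1)$ neighbors outside the row. Among these vertices we split off an \emph{anchor zone}, with probability $\nu=\sigma^{1/10}$. Each usable row has at least $0.8\nu a$ anchors. Each vertex has at most $(\nu+o(1))a$ anchor neighbors, and a vertex of a row has $O(\eps\nu a)$ of them outside its row. We also control the number of edges from the anchors of a tight row to the anchors of other tight rows. This statistic has $\sum c_v^2=O(K^2(k+1)^2a)$, so we may assume that
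\begin{equation}\label{eq:anchors}
\text{the anchors of a tight row have on average $o_\sigma(1)(k+1)$ such neighbors.}
\end{equation}

In this section all non-witness items are bundles placed on anchors, and always $t_i\le\sqrt\sigma\,a$. The placed $Y$-bundles form a proper partial coloring of $G$, with rows as colors.

\subsection{Recoloring}
A usable row $i$ is \emph{open} for $z$ if at least half of its anchors $x$ are uncovered and have the following property: no $(x,y)$ with $y\in\bar z$ is blocked by an item other than a $Y$-bundle in row $i$.

\begin{Lemma}\label{lem:open}
If $l$ witnesses have a vertex adjacent to $\bar z$, then at most $5l+o_\sigma(1)b$ usable rows are not open for $z$. This is at most $(\rho(z)/4+o_\sigma(1))b$.
\end{Lemma}

\begin{proof}
A row that is not open has at least $\nu a/4$ blocked anchors. Each pair blocks at most $(\nu+o(1))a$ anchors. Only $O(\nu b)$ pairs of $X$-bundles have a vertex adjacent to $\bar z$. There are $O(b)$ such pairs of $Y$-bundles, and each blocks $O(\sqrt\sigma\,a)$ anchors outside its own row. Finally, $z$ has at most $(\pi\rho(z)+o(1))b$ neighbors in the witness zone, and each partner is adjacent to $O(\sqrt\eps\,b)$ witnesses. So $l\le(2\pi\rho(z)+o(1))b$.
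\end{proof}

\begin{Lemma}\label{lem:place}
Assign some unplaced bundles to rows open for them, extending the partial coloring of $G$ properly. Suppose each vertex of $G$ has $O_\eps(1)$ newly assigned neighbors in each row. Suppose also that $\sum\omega_j(z)\le\theta$ for all $i,j$, summed over the vertices newly assigned to row $i$. Then these bundles can be placed compatibly, with load at most $2\theta$ on each cell.
\end{Lemma}

\begin{proof}
Let each bundle independently choose distinct anchors at random among those given by openness. Each anchor is chosen by it with probability $O(1/(\nu a))$. The clashes involving one bundle have total probability $O_\eps(\sqrt\sigma/\nu)$. The load on a cell from bundles in its own row is at most $\theta$.

In each row, at most one bundle has a partner in $D_j$, so the new bundles of that row send $O(b)$ edges to $D_j^-$. Hence the expected load on a cell from the other rows is $O(\eps)$. Apply \ref{L1} to the clashes and to the overloads for these last loads.
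\end{proof}

Let $\Gamma$ join vertices of $Z$ whose distance in $F$ is at most $20$. Then $G\subseteq\Gamma$. Every neighborhood in $G$, and every set $\{z:\omega_j(z)>0\}$, is a clique of $\Gamma$. Put $\ell=\lceil\sqrt b\rceil$.

\begin{Lemma}\label{lem:walk}
Suppose a proper partial coloring of $G$ leaves $u\ge1$ vertices uncolored. Give each $v\in Z$ a list of at least $(b+\deg_G(v))/2-10\eta b$ colors. There are distinct vertices $v_0,\dots,v_t$, with $v_0$ uncolored and $t=O(\zeta^{-1}\log(2|Z|/u))$, that can be properly recolored from their lists so that one class grows by one and the others keep their sizes. Vertices of the sequence that are adjacent in $\Gamma$ are at most $\ell$ places apart. No $\ell+1$ consecutive vertices receive a color more than twice.
\end{Lemma}

\begin{proof}
All definitions refer to the original coloring. Call $v$ \emph{free} if at least $10\eta b$ colors of its list are absent from its neighborhood. Write $v\to v'$ if $v'$ is the only neighbor of $v$ with some color in the list of $v$. A vertex that is not free has degree at least $(1-40\eta)b$ and sees at least $(1-40\eta)b$ colors of its list. So it has at least $(1-80\eta)b$ out-neighbors.

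A path $v_0\to\dots\to v_s$ from an uncolored vertex is \emph{admissible} if no color repeats among $3\ell$ consecutive vertices, and vertices more than $\ell$ places apart are distinct and nonadjacent in $\Gamma$. Giving each $v_i$ the color of $v_{i+1}$ and uncoloring $v_s$ keeps the coloring proper. We are done if $v_s$ is free, since it can take an absent color that was not used recently. We are also done if $s\ge2$, $v_s\to v_{s-1}$, and $v_s$ is not adjacent to $v_{s-2}$, since then $v_s$ can take the old color of $v_{s-1}$.

Suppose neither happens for any admissible path of length at most $t$. Count segments of these paths backwards from their last vertex $v$. For at most $80\eta b^2$ choices of the two preceding vertices, the nearer one is not an out-neighbor of $v$. In all other cases the two vertices form an edge inside $N_G(v)$. So there are at most $(1-0.9\zeta)b^2$ choices in all. Hence at most $2f^s$ segments of length $s$ end at $v$, where $f=(1-0.45\zeta)b$.

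Let $W_s$ count the admissible paths of length $s$, and put $g=(1-0.1\zeta)b$. We claim $W_{s+1}\ge gW_s$ for $s<t$, by induction. Each path has at least $(1-80\eta)b-3\ell$ extensions that obey the condition on colors. If an extension comes too close to $v_i$, where $i\le s-\ell$, then $v_s$ is one of at most $b^{30}$ vertices determined by $v_i$. The number of such extensions is therefore at most
\[
\sum_{i\le s-\ell}2b^{31}f^{s-i}W_i\le2b^{31}W_s\sum_{j\ge\ell}(f/g)^j=o(W_s).
\]
This proves the claim. Now $ug^t\le W_t\le2|Z|f^t$, which gives the bound on $t$.
\end{proof}

Let $R$ be a set of at least $(1-3\eta)b$ usable rows with $t_i\le\sqrt\sigma\,a-1$. By Lemma~\ref{lem:open} and Fact~\ref{fact:G}, the open rows of $R$ form lists as in Lemma~\ref{lem:walk}. The resulting recoloring satisfies the hypotheses of Lemma~\ref{lem:place}. Therefore:
\begin{equation}\label{eq:insert}
\text{if some $Y$-bundle is unplaced, we can raise one $t_i$ with $i\in R$ by one and keep the others.}
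\end{equation}

\subsection{Filling the tight rows}
Call $t=(t_i)$ \emph{nearly sufficient} if it vanishes off the tight rows and one of the following holds: it agrees on the tight rows with a sufficient $\tau$ such that $\sum\tau_i\le|Z|$; or $S<\eta$ and $t_i\ge q-d_i$ for all $i$. In both cases $t_i\ge|C_i|-m$ for all $i$.

\begin{Lemma}\label{lem:type2}
Let $Y$ have type 2. Starting from the empty configuration, we can place base $Y$-bundles so that $t_i\ge|C_i|-m$ for all $i$. If $X$ is dense, we can make $t$ nearly sufficient. This remains true if the lemma has first been applied to $X$.
\end{Lemma}

\begin{proof}
For each $j$, sort the vertices with $\omega_j(z)\ge w/(k+1)$ by decreasing $\omega_j$. Cut this list into groups of size $\lceil\sum_z\omega_j(z)/w\rceil$, and make each group a clique. By \ref{D1} and \eqref{eq:diss}, this adds $O(\eps\omega_j(z)b)$ edges at $z$. So the resulting graph $G^+\supseteq G$ has maximum degree at most $b$. An independent set of $G^+$ with at most $k+1$ vertices has $\omega_j$-weight at most $4w$: the first group gives at most $2w$, the later groups at most $w$, and the unlisted vertices at most $w$.

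We color $G^+$ by Theorem~\ref{theo:HS}, match classes to tight rows that are open for all their vertices, and apply Lemma~\ref{lem:place}. In that application we impose one more condition. Let $D=\min\{a,b\}^{1/2}$, and let each chosen anchor put load $1/D$ on each of its neighbors in $X$-bundles. An anchor has $O_\eps(1)$ such neighbors, and the expected loads are $o(1)$. So Lemma~\ref{lem:over} lets us assume that no vertex of an $X$-bundle has more than $D$ chosen neighbors.

If the configuration is empty, all tight rows are open. If $X$ was treated first, the extra condition shows that each class is forbidden from $O_\eps(D)$ rows. Each tight row forbids $O_\eps(1)$ classes, since anchors of tight rows and columns have $O_\eps(1)$ neighbors in bundles. By Hall's theorem, any set of classes and any set of rows then have a matching covering the smaller set, provided the larger has size $\Omega_\eps(\min\{a,b\})$. It remains to arrange the sizes.

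\emph{The bounds $t_i\ge q-d_i$.} Use $\max\{B,p_0\}=(1+o(1))B$ colors. We are done if all classes have size at least $q$. Otherwise $q\ge1$, and by \eqref{eq:par} all classes have size $q$ except for $o(b)$ \emph{short} ones of size $q-1$. If $p_0<B$, there is one short class, and we leave it out. Suppose $p_0\ge B$, and let $l$ tight rows have $d_i\ge1$. Then
\[
qp_0-l\le\Big\lfloor\sum_iq|C_i|/A\Big\rfloor\le\lfloor qn/A\rfloor\le|Z|,
\]
so there are at most $l$ short classes. If $p_0=B$, then $|Z|=qB-1$ and all $d'_j=0$, so nothing is forbidden. If $p_0>B$, then $r<q(p_0-B)$, so the $d_i$ of the tight rows sum to at least $A-q$, and $l=\Omega_\eps(a)$. In both cases we match the short classes to rows with $d_i\ge1$, and then match the others. This proves the first assertion, and also the second when $S<\eta$.

\emph{The case $\eta\le S<1/2$.} Use the same coloring. Its classes have sizes $q$ and $q+1$, with $\Omega(\eta b)$ of each. Take $\tau$ from Lemma~\ref{lem:suff}\ref{Sa}, with $R$ the set of tight rows. There $\tau_i\in\{q,q+1\}$, and the two bounds on sums show that there are enough classes of size $q+1$. Match the rows with $\tau_i=q+1$ first, then the other tight rows, and trim each class to size $\tau_i$.

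\emph{The case $S\ge1/2$, with $X$ dense.} Use $\max\{B,p\}=(1+o_\sigma(1))B$ colors. Match the $p$ largest classes to all the rows, and let $\tau$ record their sizes. Then $q\le\tau_i\le k+1$ and $\sum\tau_i\ge\min\{|Z|,pk\}\ge\sum\lambda_i$. By \eqref{eq:par}, \eqref{eq:diss} and Lemma~\ref{lem:suff}\ref{Sb}, $\tau$ is sufficient. Place only the classes of the tight rows.
\end{proof}

\begin{Lemma}\label{lem:type3}
Let $Y$ have type 3, and let $\delta\in\{\eps^{100},\eps^{200}\}$. Consider a configuration of $X$-bundles and witnesses with at most $\delta|Z|$ added items. We can place $Y$-bundles so that $t$ is nearly sufficient and there are at most $\sqrt\delta\,|Z|$ added items.
\end{Lemma}

\begin{proof}
\emph{A random start.} Take $\tau$ from Lemma~\ref{lem:suff}\ref{Sa}. Add imaginary rows to the tight rows to get $p^*=\max\{B,p_0\}$ rows, and put $h=\lfloor|Z|/p^*\rfloor$. Apply Lemma~\ref{lem:nibble}, with $s=0$ and $X_0=X$, to the union of $p^*$ cliques of order $h$ and the subgraph of $G$ induced by any $N=hp^*$ vertices. By Fact~\ref{fact:G}, $1-\deg(y)/b+\chi(x,y)=\Omega(\eps^4)$ for all pairs.

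Place each bundle assigned to a tight row on independent random anchors of that row. By \ref{N1} and the estimates in Lemmas~\ref{lem:open} and~\ref{lem:place}, the expected number of clashes among these bundles, or with the present items, is $O(\Lambda\delta|Z|)$. Weight each possible placement by the bound on its probability from \ref{N1}. The weighted load on a cell is then $O(\Lambda\eps)\le\sqrt\eps$. Loads below $N^{-2}$ contribute $o(1)$ and may be ignored. So \ref{N1} applies to overloads, and the expected number of bundles in overloads is at most $\delta|Z|$.

Fix an outcome satisfying \ref{N2} in which both numbers are $O(\Lambda\delta|Z|)$. Delete these bundles, empty the imaginary rows, and trim each row to $t_i\le\tau_i$. Declare the remaining bundles base. The \emph{deficit}, which is the sum of $\tau_i-t_i$ over the tight rows, is $O(\Lambda\delta|Z|)$.

\emph{Available pairs.} Say that $z$ is \emph{available} for a tight row if the row is open for $z$ and contains neither $z$ nor a $G$-neighbor of $z$. Put $c=\eps^5$. While we have recolored at most $\sqrt\delta\,|Z|$ vertices, every set $R$ of tight rows and every $Z'\subseteq Z$ have at least
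\begin{equation}\label{eq:rect}
c|R||Z'|-\eps^{33}b|Z|
\end{equation}
available pairs between them. This follows from \ref{N2} and Lemma~\ref{lem:open}, because each recoloring and each witness destroys $O(b)$ available pairs.

Call a tight row \emph{good} if at least $c|Z|/2$ vertices are available for it. By \eqref{eq:rect}, all but $2\eps^{28}b$ tight rows are good. We maintain $t_i\le\tau_i\le2k+1$ on the tight rows, so those that are not good contain at most $\eps^{27}|Z|$ vertices of $Z$.

We reduce the deficit one unit at a time. Each step first changes the coloring, with openness referring to the start of the step, and then applies Lemma~\ref{lem:place} once. The bundles it places are labeled added.

\emph{Raising a row.} Suppose some vertex is uncolored, and at least $c|Z|/3$ vertices are available for row $i$. We show how to raise $t_i$ by one, keeping all other sizes and leaving one other specified row untouched. This is trivial if an available vertex is uncolored. Otherwise the available vertices meet a set $R_1$ of at least $cb/8$ rows.

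Suppose at least $c^2|Z|$ vertices are uncolored. By \eqref{eq:rect}, one of them is available for some $i_1\in R_1$. Put it there, and move an available vertex from $i_1$ to $i$.

Now suppose fewer are uncolored. Then $p_0\ge(1-2c^2)b$ and $\sum(h-t_{i'})_+\le2c^2|Z|$ over the tight rows. By \eqref{eq:rect}, all but $\eps^{27}|Z|$ vertices are available for at least $cb/3$ rows. So all but $O(c^2b)$ tight rows contain at least $k/2$ such vertices. Apply Lemma~\ref{lem:walk} with lists taken from these rows, omitting $i$ and the specified row.

The sequence has length $O_\eps(\log(kb))$, so it removes fewer than $k/4$ vertices from any row. The row that grows thus retains a vertex $z'$, off the sequence, that was available for $cb/3$ rows. At most $\ell+1$ neighbors of $z'$ were recolored, so it is still available for a set $R_2$ of at least $cb/4$ rows. These rows contain at least $c^2|Z|$ vertices. By \eqref{eq:rect}, a vertex $z_2$ in some $i_2\in R_2$ is available for some $i_1\in R_1$. There are many choices, so we may take all the rows involved to be distinct. Move $z'$ to $i_2$, move $z_2$ to $i_1$, and move an available vertex from $i_1$ to $i$.

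\emph{One step.} Let $i$ be a tight row with $t_i<\tau_i$. Suppose first that $\tau_i>q-d_i$. Then a matrix for $\tau$ has a zero in row $i$. By Lemma~\ref{lem:suff}\ref{Sc}, we can drop a unit of $\tau_i$, or pass it to a row that is not tight, or pass it to a good row with $\tau_{i'}\le 2k$. In the last case we raise that row.

Now suppose $\tau_i=q-d_i$. If at least $c|Z|$ vertices are available for row $i$, take one that is uncolored or lies in a good row, and raise the row it leaves. Otherwise let $I$ be the class of row $i$, and put $L=(d_i+\sum_{z\in I}\rho(z)/2)b$. As $|I|\le q-d_i-1$, Fact~\ref{fact:G} and \eqref{eq:par} give
\[
\sum_{z\in I}|N_G[z]|\le|Z|-L.
\]
Let $U$ be the set of vertices for which row $i$ is not open. Its size is at most four times the average, over the anchors of the row, of the number of bundles blocked there. A pair whose $Y$-vertex is in a core blocks at most $2\eps b$ bundles. By \eqref{eq:wit}, an anchor is adjacent to $O(L/b+1)$ such pairs. The other blocking pairs are controlled by \eqref{eq:anchors}. Hence $|U|\le L/2+c|Z|$.

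Since fewer than $c|Z|$ vertices are available, we get $L\le4c|Z|$ and $|U|\le3c|Z|$. So the sets $N_G[z]$ with $z\in I$ cover at least $(1-4c)|Z|$ vertices. It follows that at least $(1-12c)|Z|$ vertices lie outside $U$, have exactly one neighbor in $I$, and are uncolored or in good rows. As $|I|\le k$, some $z\in I$ has at least $(1-12c)b$ neighbors of this kind. By Fact~\ref{fact:G}, two of them are nonadjacent. Uncolor $z$, move both to row $i$, and raise in turn the rows they leave.

A step uses Lemma~\ref{lem:walk} at most twice and makes at most ten other moves, so Lemma~\ref{lem:place} applies. When the deficit is $u$, at least $u$ vertices are uncolored, and the step recolors $O(\eps^{-4}\log(2|Z|/u))$ vertices. Summing over $u=O(\Lambda\delta|Z|)$ gives fewer than $\sqrt\delta\,|Z|/2$ recolorings in all.
\end{proof}

\subsection{Completing the packing}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
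In type 1 we have $q<0$, so \ref{dense1} is trivial. In the other types it follows from Lemmas~\ref{lem:type2} and~\ref{lem:type3}.

For \ref{dense2}, first apply Lemma~\ref{lem:type2} to each side of type 2. Then apply Lemma~\ref{lem:type3} to each side of type 3. If there are two, begin with the smaller of $Z$ and $Z_X$, using $\delta=\eps^{200}$, and then use $\delta=\eps^{100}$. Since $X$ is dense, all but $o_\sigma(1)b$ of the $p=(1+o_\sigma(1))b$ rows are usable and have $t_i\le\sqrt\sigma\,a-1$. So \eqref{eq:insert} applies, and can avoid any given $2\eta b$ rows.

We now make $t$ sufficient. In type 1, use \eqref{eq:insert} to place all the bundles, always avoiding the rows with $t_i>k/\eta$. Then $t$ is sufficient by Lemma~\ref{lem:suff}\ref{Sb}.

In the other types, take the vector $\tau$ from the definition of nearly sufficient. If the second alternative holds there, take $\tau$ from Lemma~\ref{lem:suff}\ref{Sa} and remove bundles until $t\le\tau$. Suppose $t_i<\tau_i$. We claim that a matrix for $\tau$ has a zero at some $(i,j)$ with $d'_j\le\eta B$. Row $i$ has $d_i-q+\tau_i$ zeros, and at most $S/\eta$ columns have $d'_j>\eta B$. If the row is not tight, the claim follows from the choice of $K$. If it is tight, then $S<\eta$ and $\tau_i>q-d_i$, and the claim follows again. By Lemma~\ref{lem:suff}\ref{Sc}, we can drop a unit of $\tau_i$, or pass it to any row outside a set of size $2\eta b$. In the second case, let \eqref{eq:insert} choose that row. Either way $\sum(\tau_i-t_i)$ decreases, so eventually $t=\tau$.

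Do the same for $t'$. By Theorem~\ref{theo:link}, there is a set $\mathcal N$ of cells with between $|C_i|-t_i$ and $|C_i|$ cells in row $i$, and between $|D_j|-t'_j$ and $|D_j|$ in column $j$. Remove bundles until all the lower bounds are equalities. The numbers of unplaced $X$-bundles and $Y$-bundles are then equal, since both are $n-|\mathcal N|-\sum t_i-\sum t'_j$.

While this number is positive, proceed as follows. Only $O(\sigma n)$ cells lie outside $\mathcal N$. So \eqref{eq:insert} lets us raise some $t_i$ for which row $i$ has at most $\sqrt\sigma\,a$ such cells. Its mirror image then lets us raise some $t'_j$ with $C_i\times D_j\in\mathcal N$. Delete this cell from $\mathcal N$, which restores the equalities. Once all bundles are placed, Lemma~\ref{lem:complete} gives a partial packing that covers every vertex.
\end{proof}

Taking $\pi=1/100$, we obtain an absolute constant $\beta>0$ such that $H$ and $F$ pack if each has fewer than $\beta n$ vertices that are $\beta$-sparse.

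\section{Proof of Theorem~\ref{theo:main}: the sparse case}\label{sec:sparse}

By symmetry, we may now assume that $F$ has at least $\beta n$ vertices that are $\beta$-sparse. We choose new constants
\[
\sigma'\ll\sigma\ll\eps\ll w\ll\theta\ll\pi\ll\gamma\ll\beta,\qquad\mu=1/200,\qquad\delta=\eps^{100},
\]
and distinguish two cases.

In \emph{Case I}, $H$ has at least $\sigma'n$ vertices that are $\sigma'$-sparse. Here we choose four of the constants again, so that $\delta\ll\pi\ll\gamma\ll\mu\ll\sigma'$. We use no rows or columns, put $Z^\circ=Y$ and $Z_X=X$, and simply maintain a partial packing.

In \emph{Case II}, $H$ has fewer such vertices. We apply Lemma~\ref{lem:dec} to both graphs, so $X$ is dense. We dissolve rows as required by the mirror image of Lemma~\ref{lem:dense}\ref{dense1}, and maintain a configuration.

In both cases put $c=\gamma^5$. Call $y\in Z^\circ$ \emph{good} if $N(y)\cap Z^\circ$ contains at least $\beta b^2/4$ nonadjacent pairs. At least $\beta n/2$ vertices are good. In Case II this holds because no vertex of a column is $\beta$-sparse, there are $O(\eps^2n)$ heads, and $O(\eps nb)$ edges leave $Z^\circ$.

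Split off zones $Y^*$ and $Y^{**}$ of $Y$, with probabilities $\gamma$ and $\mu$, and put $T=Y\setminus Y^*$. Let $Y_0=Z^\circ\cap Y^*$. Choose disjoint sets $Y_2,Y_3\subseteq T$ of good vertices, of sizes $\beta n/10$ and $10\pi n$, and let $Y_1$ be the rest of $Z^\circ$. Split $X$ into zones $X_0,\dots,X_3$, giving $X_s$ probability $|Y_s|/n$ for $s\le2$. After setting aside $o(n)$ vertices, $|X_s|=|Y_s|$ for $s\le2$. In Case II, take the witness zone of $X$ inside $X_3$, along with a further zone $X_4\subseteq X_3$ of probability $\pi$.

We apply Lemma~\ref{lem:nibble} to the classes with $s\le2$. If $x$ has degree $a$ and $N(y)\cap Z^\circ$ contains $\xi b^2$ nonadjacent pairs, then $\chi(x,y)\ge10^{-6}\gamma^2\xi-o(1)$. In Case I, the same bound holds with $\xi=\sigma'/3$ if $x$ is $\sigma'$-sparse and both vertices have full degree. The procedure is as follows.
\begin{enumerate}[label=\textbf{(Pack\arabic*)},leftmargin=*]
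\item\label{P1} In Case II, place $X$-bundles so that $t'_j\ge|D_j|-p$ for all $j$. In both cases, add $P_0$.
\item\label{P2} Give excess to the vertices that lack it, or cover them.
\item\label{P3} Add $P_1$.
\item\label{P4} In Case II, cover all of $Y$ except for some good vertices with large excess.
\item\label{P5} Cover the remaining vertices by short exchanges.
\end{enumerate}
In Case II, pairs from Lemmas~\ref{lem:nibble} and~\ref{lem:seeds} are base items. Weights $\Lambda/n$ on $X\times Z^\circ$ put weighted load $O(\Lambda\eps)$ on each cell, so Lemma~\ref{lem:over} applies to them. Items chosen greedily are added items. Greedy choices avoid the rows in which added items already cover $\sqrt\eps\,a/2$ vertices. With $l$ added items, these rows contain $O(l/\sqrt\eps)$ vertices, which is negligible in each count below.

\subsection{Creating excess}
The first part of \ref{P1} is the mirror image of Lemma~\ref{lem:dense}\ref{dense1}, and it creates $O(\sigma n)$ items. Choose $P_0$ as in \ref{N2}, and delete its pairs that clash with these items or lie in overloads. By \ref{N1}, we may assume that at most $\delta n$ pairs are deleted. Each deletion lowers the total excess on either side by at most $n$. So \ref{N2} gives the following, each with at most $\delta^{0.9}n$ exceptions.
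\begin{itemize}
\item Every $x\in X$ has excess at least $2cn$ in $T$.
\item Every good $y$, and in Case I every $y$, has excess at least $2cn$ in $X_2$.
\item In Case II, every $y\in Z^\circ$ with at least $(1-\eps^4)b$ neighbors in $Z^\circ$ has excess at least $\eps^4n$ in $X_2$. Here we use that $y$ is $\eps^3$-sparse.
\end{itemize}

\begin{Lemma}\label{lem:excess}
Step \ref{P2} can be carried out with at most $\delta^{0.8}n$ new items so that the following hold. Every vertex of a row, and every uncovered vertex of $Z_X$, has excess at least $cn$ in $T$. In Case I, every uncovered $y$ has excess at least $cn$ in $X_2$. In Case II, every uncovered $y\in Z^\circ$ has excess at least $\eps^{16}n$ in $X_2$, or has fewer than $(1-\eps^4)b$ neighbors in $Z^\circ$. These excesses come from $P_0$ and from pairs supplied by Lemma~\ref{lem:seeds}.
\end{Lemma}

\begin{proof}
\emph{The side $X$.} Let $U$ consist of the uncovered exceptional vertices of $Z_X$, together with the vertices of $X_2$ in each row that contains a vertex of excess below $cn$. Excesses within a row differ by $O(\eps n)$, so such a row consists of exceptional vertices. Thus $|U|\le\delta^{0.9}n$.

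Allow $(u,s)$ if $s\in Z^\circ\cap Y^{**}$ and the pair is unblocked. For each $u$, at most $2\gamma n$ vertices of $Z^\circ$ are blocked. Indeed, $u$ has at most $(\gamma+o(1))a$ neighbors in $X_0$, and its other covered neighbors are matched into cores. Each good $y\in T$ has at least $\beta\mu^2b^2/5$ nonadjacent pairs of neighbors in $Z^\circ\cap Y^{**}$. Hence, with $\kappa=\gamma$, every vertex with at least $\beta\mu a/10$ neighbors in $U$ is served. This includes all vertices of the rows just described. Apply Lemma~\ref{lem:seeds}, avoiding overloads in Case II.

Then greedily match the uncovered vertices of $U$ that are not served into $Z^\circ\cap Y^{**}$. This set has size at least $\beta\mu n/3$, and at most $(\beta\mu/10+3\gamma)n$ of its vertices are blocked or covered.

\emph{The side $Y$.} Let $U'$ be the set of uncovered exceptions to the second statement above in Case I, and to the third in Case II. Allow $(s,u)$ for $u\in U'$ if $s\in X_2$ is uncovered and the pair is unblocked. Each $u$ has at most $2\mu b$ covered neighbors, so all but $3\mu|X_2|$ vertices $s$ are allowed. We apply the mirror image of Lemma~\ref{lem:seeds}, with $X_2$ in place of $T$.

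In Case I, the set $X_2$ contains $\Omega(\beta\sigma'n)$ vertices whose neighborhoods have $\Omega(\beta^2\sigma'a^2)$ nonadjacent pairs in $X_2$, with absolute implied constants. As $\gamma\ll\mu\ll\sigma'$, every vertex with at least $b/2$ neighbors in $U'$ is served with $\kappa=\gamma$. Any other vertex of $U'$ never has more than $0.6b$ covered neighbors during this step.

In Case II, take $\kappa=\eps^4$. For any nonadjacent $u,u'\in U'$, most $x\in X_2$ have at least half of $N(x)\cap X_2$ allowed for each of $u$ and $u'$. Suppose $y\in U'$ has fewer than $\eps^4b$ uncovered neighbors in $Z^\circ\setminus U'$. Its neighbors in $Z^\circ\setminus(Y^*\cup Y^{**})$ are uncovered and contain $\Omega(\eps^3b^2)$ nonadjacent pairs. Most of these pairs lie in $U'$, so $y$ is served. Any other vertex of $U'$ keeps at least $\eps^4b$ uncovered neighbors during this step.

In both cases, Fact~\ref{fact:excess} lets us greedily match the uncovered vertices of $U'$ that are not served into $X_2$.
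\end{proof}

The remaining pairs of $P_0$ and the pairs supplied by Lemma~\ref{lem:seeds} are \emph{frozen}: we never remove them.

For \ref{P3}, draw $P_1$ conditionally on the original $P_0$. Delete its pairs that clash with present items or lie in overloads. By \ref{N1} and \ref{N2}, we may assume that the surviving pairs of $P_0\cup P_1$ cover all but $\delta^{0.7}n$ vertices of $Y_0\cup Y_1\cup Y_2$, and that
\begin{equation}\label{eq:final}
h_{P_0\cup P_1}\succeq c\quad\text{on }X\times Y_2.
\end{equation}

\subsection{Covering the columns}
We carry out \ref{P4}, so we are in Case II. Call $y$ \emph{safe} if it is good and the frozen pairs give it excess at least $cn$ in $X_2$. At most $\eps^{60}n$ uncovered vertices of $Z^\circ$ are unsafe.

Each of them has at least $\eps^{17}n$ unblocked positions in $X_2$. This follows from Fact~\ref{fact:excess} and Lemma~\ref{lem:excess}: either the vertex has enough excess, or it has at most $(1-\eps^4/2)b$ covered neighbors. For the second alternative, note that outside $Z^\circ$ only the witness and anchor zones have been used. All but $\eps^{50}n$ vertices of $X_2$ are uncovered or matched by $P_1$ to a safe vertex. So we can match the unsafe vertices into $X_2$ one at a time, each time uncovering at most one safe vertex.

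Next we place the bundles of the heads, one at a time. Only $O(\sqrt\eps\,b)$ vertices of each column are covered. By \ref{D2} and \ref{D3}, such a bundle therefore has at most $(1-w/4)b$ covered neighbors. As $X_4$ is even, at least $w\pi n/5$ of its vertices are unblocked for the whole bundle. There are only $O(\eps^2n)$ added items, so some permitted row contains enough uncovered core vertices of this kind.

Each row has at least $m+5\pi a$ vertices in $X_3$, and at most $\sqrt\eps\,a$ of them are matched to $Z$. Hence $|C_i|-t_i\ge m+\pi a$. By \ref{P1}, we can choose $|D_j|-t'_j$ cells in each column $j$. Lemma~\ref{lem:complete} now gives a partial packing in which every uncovered vertex of $Y$ is safe.

\subsection{The final exchanges}
In both cases we now have a partial packing with at most $11\pi n$ uncovered vertices on each side. The frozen pairs give each of them excess at least $cn$, in $T$ or in $X_2$. Step \ref{P5} repeatedly removes two unfrozen pairs and adds three. Throughout this process:
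\begin{enumerate}[label=(\roman*)]
\item all but $12\pi n$ vertices of $T$ are covered by unfrozen pairs;
\item all but $30\pi n$ vertices of $X_2$ are matched into $Y_2$ by unfrozen pairs;
\item the pairs outside $P_0\cup P_1$ block at most $40\pi n^2$ pairs of $X\times Y_2$.
\end{enumerate}
For (iii), a pair from Lemma~\ref{lem:complete} that lies in a cell blocks at most $2\eps ab$ pairs of $X\times Y_2$. There are at most $35\pi n$ other pairs outside $P_0\cup P_1$.

Take uncovered vertices $x_0\in X$ and $y_0\in Y$. Let $X'$ be the set of $x_1$ that lie in an unfrozen pair $(x_1,y_1)$ with $(x_0,y_1)$ unblocked. Let $Y'$ be the set of $y_2\in Y_2$ that lie in an unfrozen pair $(x_2,y_2)$ with $(x_2,y_0)$ unblocked. By Fact~\ref{fact:excess}, (i) and (ii), both sets have size at least $cn/2$. By \eqref{eq:final} and (iii), the number of unblocked pairs $(x_1,y_2)\in X'\times Y'$ is at least
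\[
(c^3/4-40\pi-o(1))n^2\ge c^3n^2/5.
\]
For all but $o(n^2)$ of them, $x_0,x_1,x_2$ are distinct and pairwise nonadjacent. Choose such a pair, and replace $(x_1,y_1)$ and $(x_2,y_2)$ by
\[
(x_0,y_1),\qquad(x_1,y_2),\qquad(x_2,y_0).
\]
The result is a partial packing that covers $x_0$, $y_0$ and every vertex covered before. After at most $11\pi n$ exchanges, all vertices are covered. This completes the proof of Theorem~\ref{theo:main}.\qed

\end{document}
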